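# All Bunce–Deddens algebras are selfless

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bunce–Deddens algebra of every countably infinite residually finite group, along every separating normal chain, is selfless and pure and has stable rank one and real rank zero. The tool is a one-sided version of almost finiteness that does not force amenability. It also gives strict comparison for all minimal Cantor actions of free groups. For exact groups, it shows that dynamical comparison implies strict comparison for free minimal Cantor actions with an invariant measure.

## 1. Introduction

Throughout, $G$ is a countably infinite discrete group. Let $\sigma=(G_n)$ be a decreasing chain of finite-index subgroups. The *subodometer* $G\curvearrowright \widehat G_\sigma=\varprojlim G/G_n$ is minimal and uniquely ergodic. It is *essentially free* if, for each $g\ne e$, the proportion of points of $G/G_n$ fixed by $g$ tends to $0$. This holds when the $G_n$ are normal with trivial intersection. In that case $\mathsf{BD}(G,\sigma)=C(\widehat G_\sigma)\rtimes_rG$ is called a *Bunce–Deddens algebra*.

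A C\*-algebra is *pure* if its Cuntz semigroup is almost unperforated and almost divisible. A unital C\*-algebra $A\neq\mathbb C$ with a faithful trace $\tau$ is *selfless* [R1] if its diagonal embedding into an ultrapower extends to a trace-preserving embedding of the reduced free product $(A,\tau)*(A,\tau)$.

### Previous results

For amenable $G$, Orfanos [Or] proved that $\mathsf{BD}(G,\sigma)$ has real rank zero, stable rank one and comparison of projections. All free minimal Cantor actions of amenable groups are now known to have $\mathcal Z$-stable crossed products, by Glasner and Liu [GL] together with [Ke, KS].

For nonamenable $G$, the best results I know of are the following.

* Bell's main theorem [B1, Theorem A] says that $\mathsf{BD}(F_d,\sigma)$ is selfless and pure, with stable rank one and real rank zero. He also obtains this for groups with Ozawa's property PHP [Oz], and he obtains pureness and stable rank one for acylindrically hyperbolic groups.
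* Selflessness of $C^*_r(G)$ passes to finite-index subgroups [B4]. With [B1, Theorem 4.3], this makes $\mathsf{BD}(G,\sigma)$ selfless whenever $C_r^*(G)$ is selfless.
* A minimal Cantor action has a completely selfless crossed product if the group has PHP, the action is uniquely ergodic, and it has dynamical comparison [B3]. Toyota [To] treats certain almost periodic actions of PHP groups. Earlier, Bell, Geffen and Kerr [BGK] proved stable rank one for generic actions in certain classes of minimal Cantor actions of free groups.

These results need $G$ to be C\*-simple, up to a finite normal subgroup. Since $C^*_r(G)$ need not be pure for nonamenable $G$ [B2], the paper [B1] ends by observing that a new method is required to prove pureness of every nonnuclear Bunce–Deddens algebra.

### New results

We remove all hypotheses on the group.

**Theorem 1.** *For every countably infinite residually finite group $G$ and every separating normal chain $\sigma$, the algebra $\mathsf{BD}(G,\sigma)$ is selfless and pure. It has strict comparison, stable rank one, real rank zero and a unique normalised 2-quasitrace. The same holds for the reduced crossed product of every essentially free subodometer.*

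This covers, for example, $\mathbb Z^n\rtimes \mathrm{SL}_n(\mathbb Z)$, all infinite residually finite torsion groups, and all nonexact residually finite groups. It covers $(\mathbb Z/2)\wr F_2$, whose reduced group C\*-algebra is not pure [B2]. When $G$ is not inner amenable, $\mathsf{BD}(G,\sigma)$ is not $\mathcal Z$-stable [B1, Proposition 4.7].

Theorem 1 is a special case of part (a) of the next theorem. Write $M_G(X)$ for the set of invariant probability measures. For $\mu\in M_G(X)$, let $\tau_\mu$ be the induced trace on the crossed product, and put $d_\mu(a)=\lim_n\tau_\mu(a^{1/n})$. We write $\precsim$ for Cuntz subequivalence.

**Theorem 2.** *Let $G\curvearrowright X$ be a minimal action on the Cantor set, and let $A=C(X)\rtimes_rG$. Assume one of the following.*

* **(a)** *The action has an essentially free subodometer as a factor.*
* **(b)** *$G$ has a topologically free extreme boundary.*
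* **(c)** *$G$ is exact, and the action is free, has an invariant probability measure and has dynamical comparison.*

*Then $A$ is simple and pure and has real rank zero. For $a,b\in M_r(A)_+$ with $b\neq0$,*
$$d_\mu(a)<d_\mu(b)\ \text{ for all }\mu\in M_G(X)\quad\Longrightarrow\quad a\precsim b. \tag{SC}$$
*If $M_G(X)=\emptyset$, then $A$ is purely infinite. Otherwise $A$ has stable rank one, and every normalised 2-quasitrace on $A$ is some $\tau_\mu$. If $M_G(X)=\{\mu\}$, then $(A,\tau_\mu)$ is selfless.*

*Dynamical comparison* means that whenever nonempty clopen sets satisfy $\mu(U)<\mu(W)$ for all $\mu\in M_G(X)$, the set $U$ splits into finitely many clopen pieces with disjoint translates in $W$. This property can fail for minimal Cantor actions [BP].

Cases (a) and (b) assume neither dynamical comparison nor unique ergodicity. Case (b) applies to *every* minimal Cantor action of a nonabelian free group or a nonelementary free product (see [Oz] for these boundaries). Unlike [B3], we do not claim *complete* selflessness, which fails in Theorem 1 for amenable $G$ [Oz].

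### Method

Almost finiteness [Ke] asks for tilings of the orbits in which a small part of each tile contains *both* ends of all edges between tiles. We ask only that these small parts contain *one* end of each such edge. This interpolates between Følner tilings and the paradoxical sets in arguments of Powers type, as in [Oz].

A maximality argument shows that every essentially free subodometer has such tilings (§3). A random subspace argument then finds large projections Cuntz-below any positive element (§4), and this gives comparison (§5). Sections 6 and 7 construct the tilings for cases (b) and (c).

Besides standard facts, we use three external theorems.

* **[Li]** A separable, simple, unital, stably finite, pure C\*-algebra has stable rank one.
* **[CEI, Corollary 5]** A C\*-algebra of stable rank one has real rank zero if every element of its Cuntz semigroup is the supremum of an increasing sequence of classes of projections.
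* **[R2, Theorem 1.1]** An infinite-dimensional, simple, unital, monotracial C\*-algebra with strict comparison with respect to its trace is selfless.

The last of these is used only for the selflessness assertion.

## 2. Sparse castles

Let $G$ act on the Cantor set $X$. Let $A=C(X)\rtimes_rG$, with canonical unitaries $u_g$ and expectation $E:A\to C(X)$. For $a\in M_r(A)$, put
$$\Delta_a(x)=\operatorname{Tr}\big(E(a)(x)\big),\qquad\text{so that}\qquad\tau_\mu(a)=\int\Delta_a\,d\mu .$$
Here $\operatorname{Tr}$ is unnormalised. For $x\in X$, the regular representation $\pi_x$ of $M_r(A)$ on $\ell^2(G)\otimes\mathbb C^r$ has entries $\pi_x(a)_{g,h}=E(u_g^*au_h)(x)$. The sum $\bigoplus_x\pi_x$ is faithful, and
$$\pi_x(a)_{gc,hc}=\pi_{cx}(a)_{g,h}.\tag{1}$$

A *castle* is a finite family of *towers* $(S_i,V_i)$, with $S_i\subset G$ finite and $V_i\subset X$ clopen, such that the *levels* $sV_i$ ($s\in S_i$) are all pairwise disjoint. Empty towers are discarded. The *remainder* $Z$ is the complement of the union of the levels. A *tiling* is a castle with $Z=\emptyset$.

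The *blocks at $x$* are the sets $S_ic\subset G$ with $cx\in V_i$. They partition $\{g:gx\notin Z\}$.

Fix a finite set $F\subset G$. An *edge* is a pair $(g,sg)$ with $g\in G$ and $s\in F$. Right translations preserve edges. An edge is *crossing* if its ends lie in two different blocks. For finite $S\subset G$, let $\operatorname{ed}(S)$ be the number of edges with both ends in $S$, and let $\operatorname{cr}(S)$ be the number of these that are crossing.

**Definition.** A castle is *$(F,\varepsilon)$-sparse* if $|S_i|\ge1/\varepsilon$ for all $i$, and for every $x\in X$ there is a set $Y\subset G$ such that

1. $|Y\cap B|\le\varepsilon|B|$ for every block $B$ at $x$;
2. every crossing edge has at least one end in $Y$.

The action is *sparse* if it has an $(F,\varepsilon)$-sparse tiling for all $F$ and $\varepsilon$. It is *sparse in measure* if, for all $F$ and $\varepsilon$, it has an $(F,\varepsilon)$-sparse castle with $\mu(Z)<\varepsilon$ for every $\mu\in M_G(X)$.

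The set $Y$ need not depend on $x$ continuously or equivariantly. Sparseness of a castle is preserved by subdividing its bases $V_i$, and by pulling it back along a continuous equivariant map.

**Lemma 2.1.** *Suppose that all $|S_i|\geq1/\varepsilon$, and that $\operatorname{cr}(S)\le\frac\varepsilon2|S|$ for every $x$ and every finite union $S$ of blocks at $x$. Then the castle is $(F,\varepsilon)$-sparse.*

*Proof.* Fix $x$, and give each block $B$ exactly $\lfloor\varepsilon|B|\rfloor\ge\frac\varepsilon2|B|$ slots. Allow each crossing edge to use the slots of the two blocks it meets. A finite set of crossing edges has at most $\operatorname{cr}(S)$ elements, where $S$ is the union of the blocks it meets. So Hall's condition holds.

By Hall's marriage theorem for families of finite sets, the crossing edges can be assigned distinct slots. For each crossing edge, put into $Y$ the end that lies in the block owning its slot. ∎

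A castle defines a \*-homomorphism
$$\iota:\bigoplus_i B(\ell^2(S_i)\otimes\mathbb C^r)\to M_r(A),\qquad \iota((m_i))=\sum_i\sum_{s,t\in S_i}u_s1_{V_i}u_t^*\otimes m_i(s,t).$$
The operator $\pi_x(\iota((m_i)))$ acts as $m_i$ on each block $S_ic$, and as zero off the blocks. Also $\tau_\mu(\iota((m_i)))=\sum_i\operatorname{Tr}(m_i)\mu(V_i)$.

## 3. Subodometers are sparse

For amenable groups, Weiss [We] constructed coset transversals that are Følner sets. For a general group, we take a transversal with almost as many internal edges as possible.

**Proposition 3.1.** *Every essentially free subodometer is sparse. Hence so is every Cantor action that factors onto one.*

*Proof.* Fix $F$ and $\varepsilon$. Let $\beta_n\le|F|$ be the maximum of $\operatorname{ed}(S)/|S|$ over transversals $S$ of $G/G_n$. If $m\ge n$ and $T$ is a transversal of $G_n/G_m$, then $ST=\bigsqcup_{t\in T}St$ is a transversal of $G/G_m$. So $(\beta_n)$ is nondecreasing. Call its limit $\beta$.

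Essential freeness and infiniteness of $G$ give $[G:G_n]\to\infty$. Choose $H=G_n$ and a transversal $S$ of $G/H$ with
$$|S|\ge1/\varepsilon,\qquad \operatorname{ed}(S)/|S|\ge\beta-\varepsilon/32 .$$
Let $V$ be the cylinder set over the coset $H$. The single tower $(S,V)$ is a tiling. At any point, its blocks form a right translate of the partition $\{Sh:h\in H\}$. By Lemma 2.1, it suffices to prove, for this partition, that
$$\operatorname{cr}(SK)\le\tfrac\varepsilon2|S||K|\qquad\text{for every nonempty finite }K\subset H.\tag{2}$$

For distinct $a,a'\in H$, let $w(a,a')$ be the number of edges from $Sa$ to $Sa'$. Then $w(ah,a'h)=w(a,a')$ for $h\in H$, and $\operatorname{cr}(SK)=\sum_{a\ne a'\in K}w(a,a')$.

Fix $K$. Let $\Omega=H/G_m$, and let $\Omega_0$ be the set of $\omega\in\Omega$ for which $a\mapsto a\omega$ is injective on $K$. The set $\Omega$ makes up the fixed proportion $1/|S|$ of $G/G_m$. By essential freeness, we can therefore choose $m$ with $|\Omega_0|\ge|\Omega|/2$. Fix a representative $\tilde\omega\in H$ of each $\omega\in\Omega$.

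Form a random set $C\subset\Omega_0$ by including each point independently with probability $p=1/(4|K|)$. Call $(a,\omega)\in K\times C$ *isolated* if $a\omega\notin K\omega'$ for all $\omega'\in C\setminus\{\omega\}$. Distinct isolated pairs give distinct cosets $a\omega$. So the elements $a\tilde\omega$, with $(a,\omega)$ isolated, extend to a transversal $T$ of $H/G_m$.

For a given pair $(a,\omega)$, at most $|K|$ points $\omega'$ satisfy $a\omega\in K\omega'$. Hence, for $\omega\in\Omega_0$ and distinct $a,a'\in K$, the probability that $\omega\in C$ and that both $(a,\omega)$ and $(a',\omega)$ are isolated is at least
$$p(1-2|K|p)=p/2.$$
In that event, the pair $(a\tilde\omega,a'\tilde\omega)$ contributes $w(a,a')$ to $\operatorname{cr}(ST)$. Taking expectations, some outcome satisfies
$$\operatorname{cr}(ST)\ge\frac p2\,|\Omega_0|\operatorname{cr}(SK)\ge\frac{|T|}{16|K|}\operatorname{cr}(SK).$$
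Since $\operatorname{ed}(ST)=|T|\operatorname{ed}(S)+\operatorname{cr}(ST)$, we obtain
$$\beta\ge\frac{\operatorname{ed}(ST)}{|S||T|}\ge\beta-\frac\varepsilon{32}+\frac{\operatorname{cr}(SK)}{16|S||K|}.$$
This is (2). ∎

## 4. Large projections below positive elements

The set $Y$ does not define an element of $A$. We therefore need one projection in each block that works for all possible $Y$. It comes from the concentration and net argument familiar from the Johnson–Lindenstrauss lemma.

**Lemma 4.1.** *Let $J\ge2$ be an integer and put $\gamma=1/J$. There is $\varepsilon>0$ with the following property. Let $N\ge1/\varepsilon$, and let $m\in M_N$ satisfy $0\le m\le1$. Then there is a projection $f\in M_N$ with*
$$\operatorname{rank}f\ge N-\operatorname{Tr}m-4\gamma N$$
*such that, for every diagonal projection $q$ of rank at most $\varepsilon N$, some $R\in M_N$ satisfies*
$$0\le R\le J,\qquad Rq=0,\qquad R^{1/2}mR^{1/2}\le1,\qquad fRf\ge(1+\gamma)f.$$

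*Proof.* We take $\varepsilon\le\gamma^2$, to be decreased below. It suffices to treat $q$ of rank $\ell=\lfloor\varepsilon N\rfloor$.

For $1\le j\le J$, let $p_j$ be the spectral projection of $m$ for $((j-1)\gamma,j\gamma]$, with $0$ included when $j=1$. Put $N_j=\operatorname{rank}p_j$ and $D=\sum_jj\gamma\,p_j$. Then $m\le D\le m+\gamma$. Given $q$, let $q_j\le p_j$ be the projection onto $p_jq\,\mathbb C^N$. Its rank is at most $\ell$.

Put $t_j=1-(j+2)\gamma$. If $t_j\le0$ or $N_j<\gamma^2N$, set $f_j=0$. Otherwise, we claim that there is a projection $f_j\le p_j$ of rank $k_j=\lfloor t_jN_j\rfloor$ with
$$\|q_jf_jq_j\|\le1-(j+1)\gamma\qquad\text{for every }q.\tag{3}$$

Choose $f_j\le p_j$ uniformly at random among projections of rank $k_j$. By Lévy's concentration inequality on the sphere, there are absolute constants $C_0\ge1$ and $c_0>0$ such that each unit vector $\zeta\in p_j\mathbb C^N$ satisfies
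$$\mathbb P\big(|\langle f_j\zeta,\zeta\rangle-k_j/N_j|>\gamma/2\big)\le C_0\exp(-c_0\gamma^2N_j)\le C_0\exp(-c_0\gamma^4N).$$
For each $q$, take a $\frac14$-net of at most $81^\ell$ points in the unit sphere of $q_j\mathbb C^N$. Altogether there are at most $\binom N\ell81^\ell\le(243/\varepsilon)^{\varepsilon N}$ net points. Since $\varepsilon N\ge1$, the probability that some net point deviates by more than $\gamma/2$ is at most
$$\big[(243\,C_0/\varepsilon)^{\varepsilon}\exp(-c_0\gamma^4)\big]^N.$$
This is less than $1$ when $\varepsilon$ is small in terms of $\gamma$.

The norm of a self-adjoint matrix is at most twice the largest absolute value of its quadratic form on a $\frac14$-net. So some choice of $f_j$ has $\|q_jf_jq_j-(k_j/N_j)q_j\|\le\gamma$ for all $q$. This proves (3).

Let $f=\sum_jf_j$. In all cases $\operatorname{rank}f_j\ge t_jN_j-\gamma^2N$. Therefore
$$\operatorname{rank}f\ge N-\operatorname{Tr}D-3\gamma N\ge N-\operatorname{Tr}m-4\gamma N.$$

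Given $q$, define $R=\sum_j(j\gamma)^{-1}(p_j-q_j)$. Then $0\le R\le J$ and $Rq=0$. Moreover,
$$R^{1/2}mR^{1/2}\le R^{1/2}DR^{1/2}=\sum_j(p_j-q_j)\le1.$$
Finally, $\|f_jq_jf_j\|=\|q_jf_jq_j\|$, so (3) gives $f_jRf_j\ge\frac{j+1}jf_j\ge(1+\gamma)f_j$. Since $R$ commutes with each $p_j$, summing over $j$ gives $fRf\ge(1+\gamma)f$. ∎

The next statement is a restricted invertibility theorem, in the spirit of Bourgain and Tzafriri [BT].

**Proposition 4.2.** *Let $b\in M_r(A)$ satisfy $0\le b\le1$, and let $\delta>0$. There are $F$, $\varepsilon$ and $\kappa\in(0,1)$ with the following property. For every $(F,\varepsilon)$-sparse castle, after subdividing its bases, there is a projection $f=\iota((f_i))$ such that*
$$fbf\ge\kappa f,\qquad \operatorname{rank}f_i\ge\sum_{s\in S_i}\Delta_b(sv)-\delta|S_i|\quad\text{for all } v\in V_i.$$
*In particular, $f\precsim b$.*

*Proof.* Choose $\gamma=1/J$ with $J\ge2$ and $5r\gamma\le\delta$. Take $\varepsilon$ from Lemma 4.1, and put $\eta=\gamma^2/6$. Let $y=1-b$. Choose $y'\in M_r(A)$ with finite Fourier support $F$ and $\|y-y'\|\le\eta$.

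Consider an $(F,\varepsilon)$-sparse castle. For $v\in V_i$, let $m_i(v)$ be the compression of $\pi_v(y)$ to $\ell^2(S_i)\otimes\mathbb C^r$. It is a positive contraction, it depends continuously on $v$, and
$$r|S_i|-\operatorname{Tr}m_i(v)=\sum_{s\in S_i}\Delta_b(sv).$$
Subdivide the bases so that $\|m_i(v)-m_i\|\le\eta$ on $V_i$, for fixed positive contractions $m_i$. Apply Lemma 4.1 to $m_i$, with $N=r|S_i|$, to obtain $f_i$. The rank estimate follows from $(4\gamma+\eta)r\le\delta$.

Fix $x\in X$, and take $Y$ as in the definition of sparseness. For each block $B=S_ic$, Lemma 4.1 gives a matrix $R_B$ for the projection $q$ onto $\ell^2(Y\cap B)\otimes\mathbb C^r$. Let $R=\bigoplus_BR_B$, extended by zero off the blocks.

The entries of $\pi_x(y')$ are supported on edges. Every crossing edge meets $Y$, and $R^{1/2}$ vanishes on $\ell^2(Y)\otimes\mathbb C^r$. Hence $R^{1/2}\pi_x(y')R^{1/2}$ is block diagonal. By (1), the compression of $\pi_x(y')$ to a block $S_ic$ is within $2\eta$ of $m_i$. Therefore
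$$\|R^{1/2}\pi_x(y)R^{1/2}\|\le(1+2\eta J)+\eta J=1+\gamma/2.$$

Let $\xi$ be a unit vector in the range of $\pi_x(f)$. Since $y+b=1$,
$$\sqrt{1+\gamma}\le\|R^{1/2}\xi\|\le\|R^{1/2}\pi_x(y)\xi\|+\|R^{1/2}\pi_x(b)\xi\|\le\sqrt{1+\gamma/2}+\sqrt J\,\|\pi_x(b)^{1/2}\xi\|.$$
Thus $\langle\pi_x(b)\xi,\xi\rangle\ge\kappa$, where $\kappa=\gamma\big(\sqrt{1+\gamma}-\sqrt{1+\gamma/2}\big)^2$. This holds for every $x$, so $fbf\ge\kappa f$. ∎

The conclusion persists under further subdivision of the bases. So we may apply the proposition to two elements using one castle.

Applying it to $1-a$ gives upper bounds. If $0\le a\le1$, $z\ge0$ and $f'$ is a projection, then
$$f'(1-a)f'\ge\kappa f'\ \text{ and }\ az=z\quad\Longrightarrow\quad z\precsim1-f'.\tag{4}$$
Indeed, $\|a^{1/2}f'a^{1/2}\|=\|f'af'\|\le1-\kappa$ and $a^{1/2}z=z$. So $zf'z\le(1-\kappa)z^2$, which gives $\kappa z^2\le z(1-f')z$.

## 5. Comparison and regularity

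In this section the action is minimal, and we assume:

> **(H)** Either the action is sparse, or it is sparse in measure, has an invariant probability measure and has dynamical comparison.

By minimality, each $\tau_\mu$ is faithful. We first turn inequalities between traces into pointwise inequalities, by a separation argument of Cuntz–Pedersen type.

**Lemma 5.1.** *Let $a,b\in M_r(A)_+$ with $b\ne0$, and suppose $\tau_\mu(a)<\tau_\mu(b)$ for all $\mu\in M_G(X)$. Then there is a rectangular matrix $w$ over $A$ with $w^*w=1_r$ and $\Delta_{wbw^*}>\Delta_a$ everywhere.*

*Proof.* Let $\theta=(\theta_s)_{s\in G}$ be a partition of unity in $C(X)$ with finitely many nonzero terms. Put $T_\theta h=\sum_s(\theta_sh)\circ s^{-1}$. The column $w=(u_s\theta_s^{1/2}\otimes1_r)_s$ satisfies $w^*w=1_r$ and $\Delta_{wbw^*}=T_\theta\Delta_b$.

The functions $T_\theta\Delta_b-\Delta_a$ form a convex set. Suppose none of them is strictly positive. By Hahn–Banach, there is a probability measure $\nu$ with $\nu(T_\theta\Delta_b)\le\nu(\Delta_a)$ for all $\theta$. For clopen $U$, define
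$$\bar\nu(U)=\sup\Big\{\sum_s\nu(sU_s):\ U=\bigsqcup_{s\in G}U_s\text{ a finite clopen partition}\Big\}\in[0,\infty].$$
This set function is finitely additive and $G$-invariant, and it dominates $\nu$. For locally constant $h$ with $0\le h\le\Delta_b$,
$$\int h\,d\bar\nu\le\sup_\theta\nu(T_\theta h)\le\nu(\Delta_a).$$

Since $\Delta_b\neq0$, it follows that $\bar\nu$ is finite on some nonempty clopen set. By minimality, $\bar\nu(X)<\infty$. So $\bar\nu$ extends to a nonzero finite invariant measure with $\bar\nu(\Delta_b)\le\nu(\Delta_a)\le\bar\nu(\Delta_a)$. After normalising, this contradicts the hypothesis. ∎

**Proposition 5.2.** *Let $a,b\in M_r(A)$ be positive contractions with $b\ne0$ and $\tau_\mu(a)<\tau_\mu(b)$ for all $\mu\in M_G(X)$. Then there is a projection $p$ in a matrix algebra over $A$ such that $p\precsim b$, and $z\precsim p$ whenever $z\geq0$ and $az=z$.*

*Proof.* Replace $b$ by the Cuntz equivalent element $wbw^*$ from Lemma 5.1, and enlarge $r$. We may then assume that $\Delta_b\ge\Delta_a+4\delta$ for some $\delta>0$. In particular, $4\delta\le r$.

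Apply Proposition 4.2 to $b$ and to $1-a$, using one $(F,\varepsilon)$-sparse castle from (H) with $\varepsilon<\delta/(2r)$. We obtain projections $f=\iota((f_i))\precsim b$ and $f'=\iota((f_i'))$. For $v\in V_i$,
$$\operatorname{rank}(1-f_i')\le\sum_{s\in S_i}\Delta_a(sv)+\delta|S_i|\le\operatorname{rank}f_i-2\delta|S_i|.\tag{5}$$
Put
$$p=1-f'=\iota((1-f_i'))+1_Z\otimes1_r.$$
By (4), it remains to show that $p\precsim f$. If $Z=\emptyset$, this follows from (5).

Otherwise we are in the second case of (H). Let $W$ be the union of $\lfloor2\delta|S_i|/r\rfloor\ge\delta|S_i|/r$ levels from each tower $(S_i,V_i)$. For every $\mu\in M_G(X)$,
$$\mu(W)\ge(1-\varepsilon)\delta/r>\varepsilon>\mu(Z).$$
Dynamical comparison gives $1_Z\precsim1_W$. Comparing ranks in each tower by (5), we get
$$p\precsim\iota((1-f_i'))\oplus(1_W\otimes1_r)\precsim f.\qquad∎$$

**Theorem 5.3.** *A minimal Cantor action satisfying (H) satisfies all the conclusions of Theorem 2.*

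*Proof.* For $t>0$, put $h_t(\lambda)=\min(1,\lambda/t)$. For $a\geq0$, the element $h_t(a)$ is Cuntz equivalent to $a$ and acts as a unit on $(a-t)_+$. Also $\tau_\mu(h_t(a))$ increases to $d_\mu(a)$ as $t\downarrow0$.

*Strict comparison.* Let $a,b$ be as in (SC), and fix $t>0$. By compactness of $M_G(X)$, there is $t'>0$ with $\tau_\mu(h_t(a))<\tau_\mu(h_{t'}(b))$ for all $\mu$. Proposition 5.2 gives $(a-t)_+\precsim b$. Since $t$ is arbitrary, $a\precsim b$.

*Simplicity.* Let $b\in A_+$ be nonzero. The numbers $\tau_\mu(b)$ are bounded away from $0$. So (SC) gives $1\precsim b\otimes1_n$ for large $n$, and $A$ is simple.

*The case $M_G(X)=\emptyset$.* Here (SC) gives $1\precsim b$ for all nonzero $b\in A_+$, so $A$ is purely infinite. Thus $\operatorname{Cu}(A)=\{0,\infty\}$ and $A$ is pure. It has real rank zero by [Zh].

From now on $M_G(X)\ne\emptyset$, so $A$ is stably finite. Recall that cut-downs $(a-t)_+$ of positive elements of $A\otimes\mathcal K$ are Cuntz equivalent to elements of matrix algebras over $A$.

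*Almost unperforation.* Suppose $(n+1)[a]\le n[b]$, and let $t>0$. Then $(n+1)[(a-t)_+]\le n[(b-t')_+]$ for some $t'>0$. If $(a-t)_+\neq0$, then $d_\mu((a-t)_+)<d_\mu((b-t')_+)$ for all $\mu$, and (SC) applies. Hence $[a]\le[b]$.

*Almost divisibility.* Let $a\in M_r(A)_+$ be nonzero, and let $t>0$ and $n\ge1$. It suffices to find a projection $p$ with $n[p]\le[a]$ and $[(a-t)_+]\le(n+1)[p]$.

Put $\phi=\Delta_{h_t(a)}/(n+\frac12)$. Take a castle with all $|S_i|\ge1/\varepsilon$ and with $\mu(Z)<\varepsilon$ for all $\mu$. Subdivide so that $\phi$ varies by at most $\varepsilon$ on each level. Choose $v_i\in V_i$, and choose a projection $p=\iota((p_i))$ with $\operatorname{rank}p_i=\lfloor\sum_{s\in S_i}\phi(sv_i)\rfloor$.

Then $|\tau_\mu(p)-\mu(\phi)|\le(r+2)\varepsilon$ for all $\mu$. For small $\varepsilon$, this gives
$$n\tau_\mu(p)<\tau_\mu(h_t(a))<(n+1)\tau_\mu(p)\qquad\text{for all }\mu.$$
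Now apply (SC), using $d_\mu((a-t)_+)\le\tau_\mu(h_t(a))\le d_\mu(a)$.

So $A$ is pure. By [Li], it has stable rank one.

*Real rank zero.* Let $a\in M_r(A)_+$ and $t>0$. If $h_t(a)\neq h_{t/2}(a)$, then $\tau_\mu(h_t(a))<\tau_\mu(h_{t/2}(a))$ for all $\mu$, by faithfulness. Proposition 5.2 then gives a projection $p$ with $(a-t)_+\precsim p\precsim a$. Otherwise the spectrum of $a$ misses $(0,t)$, and $p=h_t(a)$ is such a projection.

It follows that every element of $\operatorname{Cu}(A)$ is the supremum of an increasing sequence of classes of projections. Now [CEI] applies.

*Quasitraces.* Let $\rho$ be a normalised 2-quasitrace. It extends to matrix algebras and defines a lower semicontinuous dimension function $d_\rho$ [BH]. Its restriction to $C(X)$ is linear and invariant, so it is some $\mu\in M_G(X)$.

Let $a\in A_+$. Apply Proposition 4.2 to $h_t(a)$ and $1-h_t(a)$, and use (4). We obtain $f\precsim a$ and $(a-t)_+\precsim1-f'$, with
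$$\tau_\mu(f)\ge\tau_\mu(h_t(a))-\delta-\varepsilon,\qquad\tau_\mu(1-f')\le\tau_\mu(h_t(a))+\delta+\varepsilon.$$
Both $f$ and $1-f'$ are equivalent to projections in $C(X)$, so $\rho$ and $\tau_\mu$ agree on them. Letting $\delta,\varepsilon\to0$ gives
$$d_\rho((a-t)_+)\le\tau_\mu(h_t(a))\le d_\rho(a).$$
Letting $t\to0$ gives $d_\rho=d_\mu$ on $A_+$. Hence $\rho(a)=\int_0^\infty d_\rho((a-t)_+)\,dt=\tau_\mu(a)$.

*Selflessness.* If $M_G(X)=\{\mu\}$, then $A$ is infinite-dimensional, simple, unital and monotracial. It has strict comparison with respect to $\tau_\mu$, so [R2] applies. ∎

Proposition 3.1 and Theorem 5.3 prove **Theorem 2(a)**, and therefore **Theorem 1**.

## 6. Groups with an extreme boundary

An *extreme boundary* of $G$ is a minimal compact $G$-space $\Omega$ such that, for all nonempty open $U,U'\subset\Omega$, some element of $G$ maps $\Omega\setminus U$ into $U'$. It is *topologically free* if the points with trivial stabiliser are dense.

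**Proposition 6.1.** *If $G$ has a topologically free extreme boundary $\Omega$, then every minimal Cantor action of $G$ is sparse.*

*Proof.* Fix $F$ and $\varepsilon$. Orbits in $X$ are infinite, so there is a tower $(S_0,V)$ with $|S_0|\ge1/\varepsilon$ and $V\neq\emptyset$. By minimality, $X\setminus S_0V$ is a finite disjoint union of sets $g_jW_j$ with $W_j\subset V$ clopen.

Partition $V$ into clopen sets $V_i$ according to membership in the $W_j$. Put $S_i=S_0\cup\{g_j:V_i\subset W_j\}$. The towers $(S_i,V_i)$ form a tiling with all $|S_i|\geq1/\varepsilon$.

Let $K=\bigcup_iS_i$. By topological freeness, there is a nonempty open $U\subset\Omega$ with $sU\cap U=\emptyset$ for all $s\in(F\cup KK^{-1})\setminus\{e\}$. Choose $w\in G$ with $w^{-1}(\Omega\setminus U)\subset U$. The towers $(wS_i,V_i)$ again form a tiling, and we show that it is $(F,\varepsilon)$-sparse.

Fix $\omega\in\Omega$, and put $Y=\{g:g\omega\notin U\}$. If $s\in F$ and neither $g$ nor $sg$ lies in $Y$, then $s=e$. So $Y$ meets every crossing edge.

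Suppose that $wsc$ and $ws'c$ both lie in $Y$, where $s,s'\in S_i$. Then $sc\omega$ and $s'c\omega$ both lie in $U$, which forces $s=s'$. So $Y$ meets each block in at most one point. ∎

With Theorem 5.3, this proves **Theorem 2(b)**.

## 7. Exact groups

The next proposition is an analogue of the theorem of Kerr and Szabó [KS] that free Cantor actions of amenable groups are almost finite in measure.

**Proposition 7.1.** *Every free Cantor action of an exact group is sparse in measure.*

Let $\Sigma=\{0,1\}^G$, with the shift $(sx)(g)=x(gs)$ and the uniform product measure $\lambda$. This action is mixing and essentially free. We construct a castle in $\Sigma$ and then pull it back.

**Lemma 7.2.** *If $G$ is exact, then for all $F$ and $\varepsilon$ there is an $(F,\varepsilon)$-sparse castle in $\Sigma$ whose remainder satisfies $\lambda(Z)<\varepsilon$.*

*Proof.* Choose $\eta>0$ with $\sqrt{5\eta}/\varepsilon+4\eta/\varepsilon+\eta<\varepsilon$. Define the *value* of a tiling of $\Sigma$ to be $\sum_i(\operatorname{ed}(S_i)-1)\lambda(V_i)$. This is at most $|F|$. Fix a tiling whose value is within $\eta$ of the supremum. Replacing towers $(S,V)$ by $(Ss^{-1},sV)$, we may assume that $e\in S_i$ for all $i$. Put $K=\bigcup_iS_i$.

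Call a tower $(S,W)$ *compound* if $S=\bigsqcup_{j=1}^{n(S)}S_{i_j}c_j$ with $c_jW\subset V_{i_j}$ for each $j$. Given a castle of compound towers, we form a new tiling by adding these towers and deleting each $c_jW$ from the base $V_{i_j}$. The value increases by at most $\eta$, so
$$\sum_{(S,W)}\big(\operatorname{cr}(S)+n(S)-1\big)\lambda(W)\le\eta.\tag{6}$$

*Step 1: most blocks are large.* Split $V=\bigsqcup_iV_i$ into clopen sets $V',V''$ of equal measure. By mixing, some $g\in G$ satisfies $\lambda(V'\cap g^{-1}V'')\ge\lambda(V)^2/5$. The compound towers
$$\big(S_i\sqcup S_jg,\ \ V'\cap V_i\cap g^{-1}(V''\cap V_j)\big)$$
form a castle. So (6) gives $\lambda(V)\le\sqrt{5\eta}$. Hence the union $Z_1$ of the towers with $|S_i|<1/\varepsilon$ has measure at most $\sqrt{5\eta}/\varepsilon$.

*Step 2: density is detected at a bounded scale.* Exactness is equivalent to property A [BO, Theorem 5.1.6]. So there are a finite set $L\subset G$ and probability measures $\xi_c$ on $G$, for $c\in G$, such that $\xi_c$ is supported in $L^{-1}c$ and
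$$\|\xi_c-\xi_{hc}\|_1\le1\qquad\text{for }h\in K^{-1}FK.$$
If an edge joins the blocks $S_ic$ and $S_jc'$, it follows that $\sum_z\min(\xi_c(z),\xi_{c'}(z))\ge\frac12$. Put $M=KL$.

Call a finite union $S$ of blocks at a point *dense* if $\operatorname{cr}(S)>\frac\varepsilon4|S|$. We claim that every finite union $S$ of blocks with $\operatorname{cr}(S)>\frac\varepsilon2|S|$ contains a dense union lying in some $Mz$.

To see this, let $S_{z,t}$, for $t>0$, be the union of the blocks $S_ic\subset S$ with $\xi_c(z)>t$. Then $S_{z,t}\subset Mz$, and
$$\sum_z\int_0^1|S_{z,t}|\,dt=|S|,\qquad\sum_z\int_0^1\operatorname{cr}(S_{z,t})\,dt\ge\tfrac12\operatorname{cr}(S).$$
So some $S_{z,t}$ is dense.

*Step 3: remove the dense unions.* By essential freeness, there is a clopen set $\Sigma_0$ with $\lambda(\Sigma\setminus\Sigma_0)\le\eta/(|M||K|)$ such that $g\mapsto gx$ is injective on $M$ for each $x\in\Sigma_0$. Partition $\Sigma_0$ into finitely many clopen sets $W$ with two properties: $(M,W)$ is a tower, and the set of pairs $(i,c)$ with $S_ic\subset M$ and $cx\in V_i$ is the same for all $x\in W$.

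Run through the finitely many pairs $(S,W)$ for which $S\subset M$ is dense at the points of $W$. For each pair, select the tower $(S,W')$, where $W'$ consists of those $x\in W$ for which $Sx$ misses all previously selected towers. The selected towers form a castle of compound towers. By (6), their union $Z_2$ has measure at most $4\eta/\varepsilon$.

Put $Z_3=M(\Sigma\setminus\Sigma_0)$. By construction, if $S\subset M$ is dense at any $x\in\Sigma$, then $Sx$ meets $Z_2\cup Z_3$. The same holds if $S\subset Mz$, because $Sz^{-1}$ is then dense at $zx$.

Delete from each $V_i$ the points $v$ for which $S_iv$ meets $Z_1\cup Z_2\cup Z_3$. The sets $Z_1$ and $Z_2$ are already unions of sets $S_iv$. So the resulting castle has a remainder of measure at most
$$\lambda(Z_1)+\lambda(Z_2)+|K|\lambda(Z_3)<\varepsilon.$$
Its blocks have size at least $1/\varepsilon$, and no dense union of them lies in any $Mz$. By Step 2 and Lemma 2.1, it is $(F,\varepsilon)$-sparse. ∎

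The last lemma is a uniform form of the Abért–Weiss theorem [AW]. Such forms go back to Elek and to Bernshteyn. We include a proof by the method of conditional expectations.

**Lemma 7.3.** *Let $G\curvearrowright X$ be a free Cantor action, and let $Z\subset\Sigma$ be clopen. There is a continuous equivariant map $\Phi:X\to\Sigma$ with $\mu(\Phi^{-1}Z)\le\lambda(Z)$ for all $\mu\in M_G(X)$.*

*Proof.* Membership in $Z$ depends only on the coordinates in a finite set $D$. By freeness, there is a clopen partition $X=P_1\sqcup\dots\sqcup P_n$ such that, for every $x$, the points $gx$ ($g\in D$) lie in distinct pieces. We define $\chi:X\to\{0,1\}$ on $P_1,\dots,P_n$ in turn, and put $\Phi(x)(g)=\chi(gx)$.

Let $\zeta_j(x)$ be the probability that the pattern $(\chi(gx))_{g\in D}$ belongs to $Z$ when the values at points outside $P_1\cup\dots\cup P_j$ are independent fair bits. Thus $\zeta_0=\lambda(Z)$ and $\zeta_n=1_{\Phi^{-1}Z}$.

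For $y\in P_j$ and $g\in D$, the only point of $Dg^{-1}y$ in $P_j$ is $y$. So $\zeta_j(g^{-1}y)$ is determined by $\chi(y)$ and the earlier choices. Its average over the two possible values of $\chi(y)$ is $\zeta_{j-1}(g^{-1}y)$. We can therefore let $\chi(y)$ be the least bit for which
$$\sum_{g\in D}(\zeta_j-\zeta_{j-1})(g^{-1}y)\le0.$$
Inductively, this choice is locally constant in $y$.

The function $\zeta_j-\zeta_{j-1}$ is supported on the disjoint union $\bigsqcup_{g\in D}g^{-1}P_j$. So $\mu(\zeta_j)\le\mu(\zeta_{j-1})$ for every invariant $\mu$. Hence $\mu(\Phi^{-1}Z)=\mu(\zeta_n)\le\lambda(Z)$. ∎

Pulling back the castle of Lemma 7.2 along $\Phi$ proves Proposition 7.1. With Theorem 5.3, this proves **Theorem 2(c)**. ∎
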